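\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\inprod}[2]{\langle #1,\,#2\rangle}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\Diag}{{\rm Diag}}
\newcommand{\wt}{\widetilde}

\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newtheorem{theorem}{Theorem}

\begin{document}

\title{A recursively preconditioned interior-point method for Linear Programming
with bit complexity quasi-linear in $L$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The linear systems of an interior-point method (IPM) for linear programming (LP) become extremely ill-conditioned near optimality. As a result, the known complexity bounds pay for the precision twice: once in the number of iterations and once in the word length. For an LP with $n$ variables whose integer data have subdeterminants at most $2^L$, $L\ge n$, the best bound known to us for an exact solution is $\wt O(n^\omega L^2)$ bit operations, where $\omega$ is the exponent of matrix multiplication. We show that the second payment can be avoided. We propose a deterministic, recursively preconditioned interior-point ({\sc Recip}) method that solves the LP exactly in $O(n^\omega L\log^4L)$ bit operations. Up to logarithmic factors, this is the cost of one Gaussian elimination on $L$-bit numbers. Every linear system solved by {\sc Recip} has condition number $O(n)$, whatever the data and the accuracy, and is solved with $O(\log n)$-bit numbers. Longer numbers are needed only to update a preconditioner by matrix products, which we organize as in the fast Euclidean algorithm. The same results hold for convex quadratic programs and monotone linear complementarity problems. The method does not exploit sparsity, and we make no claim about its practical performance.
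\end{abstract}

\section{Introduction}

Interior-point methods (IPMs) give the best known complexity bounds for general linear programming (LP), but the condition number of their normal equation can grow polynomially in the reciprocal of the duality gap. In practice this restricts the use of iterative solvers. It led Li, Sun and Toh \cite{LST} to propose a semismooth Newton proximal augmented Lagrangian method, whose linear systems have bounded condition numbers as long as the penalty parameter is bounded. They point out that this bound has to be traded against the convergence rate. In complexity theory the same ill-conditioning appears in the word length. To solve an LP exactly, an IPM halves the gap $O(L)$ times, where $L$ bounds the bit length of the subdeterminants of the data, and it does the linear algebra with $O(L)$-bit numbers. Since Karmarkar's paper \cite{Karmarkar}, the power of $n$ in the resulting bit complexity has been lowered many times, while the factor $L^2$ has stayed. This factor is not a minor one: even for a dense $0$-$1$ matrix, $L$ is typically of order $n\log n$.

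Our aim is to show that ill-conditioning need not cost more than logarithmic factors. We design a recursively preconditioned interior-point ({\sc Recip}) method with the following properties: (a) it is deterministic and solves an LP exactly in $O(n^\omega L\log^4L)$ bit operations; (b) every linear system that it solves has condition number $O(n)$ and is solved with $O(\log n)$-bit numbers; (c) between its initialization and its final rounding, longer numbers occur only in matrix products, and a word length of order $2^j\log n$ is needed only once per $2^j$ iterations.

We treat the primal and dual problems
\begin{eqnarray*}
\mbox{(P)} & \min\big\{c^Tx \mid Ax=b,\ x\ge0\big\}, &\\[3pt]
\mbox{(D)} & \max\big\{b^Ty \mid A^Ty\le c\big\}, &
\end{eqnarray*}
where $A\in\Z^{m\times n}$, $b\in\Z^m$, $c\in\Z^n$ and $m\le n$. We assume neither feasibility nor full row rank. The optimality conditions of (P) and (D), like those of a convex quadratic program, form a linear complementarity problem
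\[
\mbox{LCP}(M,q)\qquad x\ge0,\quad s=Mx+q\ge0,\quad \inprod{x}{s}=0,
\]
and we work with this problem under the following assumption.
\begin{assumption}\label{ass:mono}
The square matrix $M$ is monotone, i.e., $\inprod{x}{Mx}\ge0$ for all $x$.
\end{assumption}

For integer data with entries of at most $\ell$ bits, property (a) gives the bound $\wt O(n^{\omega+1}\ell)$ for an exact solution, in place of $\wt O(n^{\omega+2}\ell^2)$. With classical matrix multiplication it is $\wt O(n^4\ell)$, the cost of solving one square linear system by fraction-free Gaussian elimination \cite{Bareiss}. We also obtain the bound $\wt O(n^\omega\ell)$ for computing a solution with residuals $2^{-\ell}$, provided that an exact solution of norm at most $2^\ell$ exists. No condition number enters this bound.

Karmarkar's method uses $O(n^{3.5}L)$ arithmetic operations on $O(L)$-bit numbers. The number of operations was reduced by Renegar \cite{Renegar}, Vaidya \cite{Vaidya}, Cohen, Lee and Song \cite{CLS}, and van den Brand \cite{Brand}, among others. Kojima, Mizuno and Yoshise \cite{KMY} treated the monotone LCP. Very recently, Jiang, Kyng and Z\"ocklein \cite{JKZ} gave a randomized method with $n^{\omega+o(1)}$ operations per halving of the gap for every value of $\omega$. These bounds charge the same for the inversion of a normal matrix whatever its condition number. The bit complexity of LP in matrix multiplication time was settled by Ghadiri, Peng and Vempala \cite{GPV}. Their bound contains the product of two logarithms of the accuracy and condition parameters, and it is $\wt O(n^\omega L^2)$ when an exact solution is wanted. In another direction, Tardos \cite{Tardos} removed $b$ and $c$ from the count of arithmetic operations, and a strongly polynomial algorithm has recently been announced \cite{OpenAI-LP}. The refinement in \cite{SP50} takes $O(nm^2+m^{50})$ operations, so for $m$ of order $n$ it does not compete with the bounds above in the bit model.

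Several authors have attacked the conditioning directly. Monteiro, O'Neal and Tsuchiya \cite{MOT} proved that a maximum weight basis preconditions the normal matrix uniformly along the central path, and Schork and Gondzio \cite{SG} made basis preconditioning practical. The bound in \cite{MOT} depends on $A$ and can be exponential in $L$. Gleixner and Steffy \cite{GS} showed that polynomially many calls to a limited-precision LP oracle yield an exact solution, but the oracle is assumed to reach its precision however ill-conditioned its input is.

{\sc Recip} rests on the following observation. Suppose that the scaled feasible set is described by a well-conditioned basis. Then the next $h$ halvings of the gap depend only on the leading $O(h\log n)$ bits of this basis, and their whole effect is to multiply it on the left and on the right by matrices with $O(h\log n)$-bit entries. We can therefore carry out $h/2$ halvings on a truncated basis, apply the resulting matrices to the untruncated one, truncate again, and carry out the other $h/2$. This is the scheme of Lehmer, Knuth and Sch\"onhage \cite{Lehmer,Knuth,Schonhage} for the Euclidean algorithm, which Novocin, Stehl\'e and Villard \cite{NSV} brought to lattice reduction. To our knowledge it has not been applied to IPMs. To use it we need an iteration that sees only $O(\log n)$ bits of the problem, keeps the iterate {\em exactly} feasible, restores the conditioning of the basis, and costs $\wt O(n^\omega)$ bit operations. For this iteration we take two ideas from \cite{JKZ}: one matrix inversion suffices for a long step, and the coordinates should be updated at rates that grow with their size. We do not solve the fixed-point equation of \cite{JKZ}. An average of crude integer iterates turns out to be enough, and this removes rounding errors from the analysis of the inner loop.

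The paper proceeds as follows. Section \ref{sec:mpr} presents the inner loop. Section \ref{sec:recip} builds {\sc Recip} from it and bounds its bit complexity. Section \ref{sec:ls} deals with the linear systems. Section \ref{sec:exact} supplies the starting point and the final rounding, and contains the main results, Theorems \ref{thm:approx}--\ref{thm:lp}. The last section lists what remains open.

\medskip
\noindent{\bf Notation.} The vector of all ones is $e$, and $\norm{\cdot}$ is the Euclidean or spectral norm. Inequalities and absolute values of vectors are taken entrywise, and logarithms are to base $2$. A {\em power of two} may have a negative exponent. A {\em $b$-bit number} is an integer multiple of $2^{-b}$ of absolute value at most $2^b$. Bit operations are counted on a random access machine, and $\wt O$ hides logarithmic factors. We fix $\omega\in[2,3]$ such that a recursive bilinear algorithm over the rationals multiplies $n\times n$ matrices in $O(n^\omega)$ operations. One may take $\omega=3$ or $\omega=2.372$ \cite{ADW}, or any $\omega>9/4$ according to the preprint \cite{OpenAI-MM}. With fast integer multiplication \cite{HH}, a product of matrices with $O(n)$ rows and columns and $b$-bit entries, $b\ge\log n$, costs $O(n^\omega b\log b)$ bit operations. In Sections \ref{sec:mpr}--\ref{sec:ls}, $n\ge2$ is the order of the complementarity problem.

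\section{A multirate Peaceman--Rachford algorithm}
\label{sec:mpr}

In this section we are given a matrix $P\in\R^{n\times n}$ and a positive pair $(u^0,v^0)$. We look for a point of the affine set
\[
\big\{(u^0+P\xi,\ v^0+(I-P)\xi)\mid \xi\in\R^n\big\}
\]
whose complementarity products are bounded from below and have a small sum. We put $\kappa=2^{14}$ and $\Gamma=10^6$. No attempt is made to optimize constants.

\begin{assumption}\label{ass:mpr}
The entries of $P,u^0,v^0$ are $O(\log n)$-bit numbers, and
\[
\norm{2P-I}\le1,\qquad u^0,v^0\ge50e,\qquad \norm{u^0}^2+\norm{v^0}^2\le\Gamma n .
\]
\end{assumption}
The first inequality implies that $\norm{P}\le1$, $\norm{I-P}\le1$ and
\begin{equation}\label{eq:Pmono}
\inprod{P\xi}{(I-P)\xi}=\tfrac14\big(\norm{\xi}^2-\norm{(2P-I)\xi}^2\big)\ge0\qquad\forall\,\xi\in\R^n .
\end{equation}

For $z\in\Z^n$, let $\hat u_i,\hat v_i$ be the smallest positive integers with $\hat u_i-\hat v_i=z_i$ and $\hat u_i\hat v_i\ge\kappa$. By minimality, $(\hat u_i-1)(\hat v_i-1)<\kappa$ and $\min(\hat u_i,\hat v_i)\le128$. Hence $w:=\hat u+\hat v$ satisfies
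\begin{equation}\label{eq:hyp}
\kappa\le\hat u_i\hat v_i\le\kappa+w_i,\qquad w_i\le|z_i|+256 .
\end{equation}
The point of the affine set with the same sum $w$ is
\[
u=u^0+P(w-u^0-v^0),\qquad v=v^0+(I-P)(w-u^0-v^0).
\]
We define the residual $f$ and a merit function $g$ by
\[
f:=\hat u-u=v-\hat v,\qquad g:=\inprod{u}{v}+\tfrac14\norm{f}^2+\Gamma n .
\]
All these quantities are functions of $z$. The map $z\mapsto z-2f=u-v$ is an integer version of the Peaceman--Rachford map for the affine set and the hyperbola $u_iv_i=\kappa$.

\begin{lemma}\label{lem:point}
Under Assumption \ref{ass:mpr}, it holds for all $z\in\Z^n$ that:
\begin{enumerate}
\item[(a)] $g\ge50\norm{w}_1$;
\item[(b)] $\frac{49}{50}\,g\le(\kappa+\Gamma)n+\inprod{z}{f}-\frac34\norm{f}^2$;
\item[(c)] $\norm{f}\le2\norm{z}_1+2600n$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) By \eqref{eq:Pmono}, $\inprod{u-u^0}{v-v^0}\ge0$. Therefore
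\begin{align*}
\inprod{u}{v}&\ge\inprod{\hat u}{v^0}+\inprod{\hat v}{u^0}+\inprod{f}{u^0-v^0}-\inprod{u^0}{v^0}\\
&\ge50\norm{w}_1-\tfrac14\norm{f}^2-\norm{u^0-v^0}^2-\inprod{u^0}{v^0}.
\end{align*}
Moreover, $\norm{u^0-v^0}^2+\inprod{u^0}{v^0}\le\norm{u^0}^2+\norm{v^0}^2\le\Gamma n$.

(b) We have $\inprod{u}{v}=\inprod{\hat u-f}{\hat v+f}=\inprod{\hat u}{\hat v}+\inprod{z}{f}-\norm{f}^2$. By \eqref{eq:hyp} and (a), $\inprod{\hat u}{\hat v}\le\kappa n+g/50$. Substituting into the definition of $g$ gives the claim.

(c) Since $f=\hat u-Pw-(I-P)u^0+Pv^0$, we get $\norm{f}\le2\norm{w}_1+2000\sqrt n$. Now use \eqref{eq:hyp}.
\end{proof}

Fix powers of two $J=O(\log n)$ and $Q=O(n\log n)$ with
\begin{equation}\label{eq:JQ}
Q\ge2^{25}nJ,\qquad J\ge12\log Q,
\end{equation}
and let $N=JQ$. The algorithm below moves an auxiliary vector $\zeta$ against the residual, with a separate speed $p_i$ for each coordinate. The integer vector $z$ follows $\zeta$ with a delay. A superscript $k$ on $\hat u,\hat v,w,u,v,f,g$ means evaluation at $z^k$.

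\begin{algorithm}[H]
\caption{{\sc Mpr}: A multirate Peaceman--Rachford algorithm ({\sc Mpr}$(P,u^0,v^0)$)}
Set $\zeta^0=z^0=0$ and $p^0=e$, and regard every coordinate as refreshed at time $0$. For $k=0,\ldots,N-1$, do the following.
\begin{description}
\item[Step 1.] Compute $\zeta^{k+1}=\zeta^k-Q^{-1}\Diag(p^k)f(z^k)$.
\item[Step 2.] For each $i$, set $p_i^{k+1}=2p_i^k$ if $|\zeta_i^{k+1}|>p_i^k$, and $p_i^{k+1}=p_i^k$ otherwise.
\item[Step 3.] If $p_i$ has just been doubled, or if $i$ was last refreshed at or before time $k+1-Q/(4p_i^k)$, {\em refresh} $i$ at time $k+1$: let $z_i^{k+1}$ be an integer nearest to $\zeta_i^{k+1}$. Otherwise keep $z_i^{k+1}=z_i^k$.
\end{description}
Return $\xi=\frac1N\sum_{k<N}w(z^k)-u^0-v^0$, \ $\bar u=u^0+P\xi$ and $\bar v=v^0+(I-P)\xi$.
\end{algorithm}

The symbols $u^0,v^0$ always denote the given pair; we write $u(z^k),v(z^k)$ when these two vectors are needed at an iterate.

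\begin{proposition}\label{prop:energy}
Suppose that Assumption \ref{ass:mpr} holds. For $K=0,\ldots,N$, we have $|\zeta^K|\le p^K$, $\norm{p^K}_1\le Q/8$ and
\begin{equation}\label{eq:energy}
\frac{49}{50}\sum_{k<K}g^k+\frac Q4\big(\norm{p^K}_1-n\big)\le(\kappa+\Gamma+1)nK .
\end{equation}
\end{proposition}
\begin{proof}
The case $K=0$ is clear. Let $K\ge1$ and suppose that the claims hold for all $k<K$. For such $k$, the integer $z_i^k$ is a rounding of some $\zeta_i^r$ with $r\le k$, and $|\zeta_i^r|\le p_i^r\le p_i^k$. As $p_i^k$ is an integer, $|z^k|\le p^k$. Lemma \ref{lem:point}(c) then gives $\norm{f^k}\le Q/4+2600n\le Q$. Thus $|\zeta^{k+1}|\le2p^k$, and Step 2 ensures that $|\zeta^{k+1}|\le p^{k+1}$.

Let $\Phi^k=\sum_i(\zeta_i^k)^2/(2p_i^k)$. Since $p_i^k\le Q/8$, Step 1 changes this sum by at most
$-\inprod{\zeta^k}{f^k}/Q+\norm{f^k}^2/(16Q)$. A doubling in Step 2 lowers it by $(\zeta_i^{k+1})^2/(4p_i^k)\ge(p_i^{k+1}-p_i^k)/4$. From $\Phi^0=0\le\Phi^K$ we obtain
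\begin{equation}\label{eq:zeta}
\sum_{k<K}\inprod{\zeta^k}{f^k}\le\frac1{16}\sum_{k<K}\norm{f^k}^2-\frac Q4\big(\norm{p^K}_1-n\big).
\end{equation}

Next we bound the delay. Fix $i$ and a time $r<K$ at which $i$ is refreshed. Let $W$ be the set of times $k$ with $r\le k<K$ that precede the next refresh of $i$. On $W$ the speed $p_i^k$ is constant, and $|W|\le\nu:=Q/(4p_i^r)$. For $k\in W$, the Cauchy--Schwarz inequality gives
\[
(\zeta_i^k-\zeta_i^r)^2=\frac1{16\nu^2}\Big(\sum_{j=r}^{k-1}f_i^j\Big)^2\le\frac1{16\nu}\sum_{j\in W}(f_i^j)^2 .
\]
Also $(z_i^k-\zeta_i^k)^2\le\frac12+2(\zeta_i^k-\zeta_i^r)^2$. Summing over $k\in W$, over all such sets $W$ and over $i$, we get
\[
\sum_{k<K}\norm{z^k-\zeta^k}^2\le\frac{nK}2+\frac18\sum_{k<K}\norm{f^k}^2 .
\]
Together with \eqref{eq:zeta} and $\inprod{z-\zeta}{f}\le\norm{z-\zeta}^2+\frac14\norm{f}^2$, this yields
\[
\sum_{k<K}\inprod{z^k}{f^k}\le\frac{nK}2+\frac7{16}\sum_{k<K}\norm{f^k}^2-\frac Q4\big(\norm{p^K}_1-n\big).
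\]
Summing Lemma \ref{lem:point}(b) over $k<K$ now proves \eqref{eq:energy}. Finally, $g^k\ge0$ by Lemma \ref{lem:point}(a), so \eqref{eq:energy} and \eqref{eq:JQ} imply that
$\norm{p^K}_1\le n+4(\kappa+\Gamma+1)nJ\le2^{22}nJ\le Q/8$.
\end{proof}

\begin{theorem}\label{thm:mpr}
Under Assumption \ref{ass:mpr}, Algorithm {\sc Mpr} can be executed without rounding errors in $O(n^2\log^2n)$ arithmetic operations on $O(\log n)$-bit numbers. Its output satisfies
\begin{equation}\label{eq:out}
\bar u,\bar v\ge\tfrac34e,\qquad \bar u_i\bar v_i\ge96^2\ \ \forall\,i,\qquad
\inprod{\bar u}{\bar v}\le38000n,\qquad \norm{\bar u+\bar v}_1\le21000n .
\end{equation}
\end{theorem}
\begin{proof}
By linearity, $\bar u$ and $\bar v$ are the averages of $u(z^k)$ and $v(z^k)$ over $k<N$. Let $U,V,\bar f$ be the averages of $\hat u^k,\hat v^k,f^k$, so that $\bar u=U-\bar f$ and $\bar v=V+\bar f$. We have
\[
\frac1Q\sum_{k<N}f_i^k=\sum_{k<N}\frac{\zeta_i^k-\zeta_i^{k+1}}{p_i^k}.
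\]
Over a run of steps with constant $p_i^k$, the sum on the right telescopes to a number of absolute value at most $3$, because $|\zeta^k|\le p^k$ and $|\zeta^{k+1}|\le2p^k$. There are at most $\log Q$ runs. Hence $|\bar f_i|\le3\log Q/J\le1/4$. Now $U,V\ge e$, and $U_iV_i\ge\kappa$ by \eqref{eq:hyp} and the Cauchy--Schwarz inequality. Thus $\bar u\ge\frac34U$ and $\bar v\ge\frac34V$, which gives the first two claims, since $9\kappa/16=96^2$.

By \eqref{eq:energy}, the average of $g^k$ is at most $\frac{50}{49}(\kappa+\Gamma+1)n\le1038000n$. The function $\inprod{u}{v}$ is convex on the affine set by \eqref{eq:Pmono}, and it is at most $g-\Gamma n$ at each iterate. This gives the third claim. The fourth follows from Lemma \ref{lem:point}(a), as $\bar u+\bar v$ is the average of $w^k$.

There are $N=O(n\log^2n)$ iterations, and each costs $O(n)$ operations once $f^k$ is known. Coordinate $i$ is refreshed at most $4Jp_i^N+\log Q$ times, so there are $O(n\log^2n)$ refreshes in total. A refresh changes one entry of $\hat u$ and of $w$, and $f$ is updated with one column of $P$ in $O(n)$ operations. The vectors $z^k$ are integral and we divide only by $Q$ and $N$. Thus all numbers are multiples of $2^{-O(\log n)}$, and we have seen that they are polynomially bounded.
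\end{proof}

\section{A recursively preconditioned interior-point method}
\label{sec:recip}

We store the scaled feasible set and the current iterate in a single matrix. Let $\tau=500\sqrt n$.

\begin{definition}
A matrix $Z=\left[\begin{smallmatrix}E&u\\F&v\end{smallmatrix}\right]$ with $E,F\in\R^{n\times n}$ and $u,v\in\R^n$ is a {\em frame} if
\begin{enumerate}
\item[(F1)] $\inprod{E\xi}{F\xi}\ge0$ for all $\xi\in\R^n$;
\item[(F2)] the singular values of $E+F$ lie in $[1/\tau,\tau]$;
\item[(F3)] $u,v\ge64e$ and $\norm{u}^2+\norm{v}^2\le7\cdot10^5n$.
\end{enumerate}
\end{definition}

A frame describes the monotone affine set $\{(u+E\xi,v+F\xi)\mid\xi\in\R^n\}$. Condition (F2) says that this description is well conditioned, and (F3) says that $(u,v)$ lies in a wide neighborhood of the central path. We will often use the following consequence of (F1):
\begin{equation}\label{eq:F1}
\norm{(E-F)\xi}^2\le\norm{E\xi}^2+\norm{F\xi}^2\le\norm{(E+F)\xi}^2 .
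\end{equation}
In particular, every frame has norm $O(\sqrt n)$.

The method passes from $Z$ to $DZT$, where
\begin{equation}\label{eq:DT}
D=\Diag(t_1^{-1},\ldots,t_n^{-1},t_1,\ldots,t_n),\qquad
T=\begin{bmatrix}*&*\\0&2^h\end{bmatrix}\in\R^{(n+1)\times(n+1)},
\end{equation}
and the $t_i$ are powers of two. The matrix $T$ changes the basis, moves the iterate within the affine set, and magnifies it by $2^h$. The scaling $D$ preserves the products $u_iv_i$. Hence, if $DZT$ is again a frame, the bound on the unscaled gap has been divided by $4^h$. We call $(D,T)$ an {\em $h$-step} if it has the form \eqref{eq:DT}, the entries of $D$ and $T$ are multiples of $2^{-\beta h}$, and $\norm{D},\norm{T}\le2^{\beta h}$. The integer $\beta=O(\log n)$ is fixed in Proposition \ref{prop:stage}.

\subsection{A single stage in fixed precision}

The following algorithm sees only an approximation $\wt Z$ of the frame. We mark the blocks of $\wt Z$ with a tilde, and we let $\eta$ be the largest power of two not exceeding $10^{-7}/n$.

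\begin{algorithm}[H]
\caption{{\sc Stage}: One iteration in fixed precision ({\sc Stage}$(\wt Z)$)}
\begin{description}
\item[Step 1.] Round the entries of $\wt Z$ to $O(\log n)$-bit numbers, changing $\wt Z$ by at most $\eta/(32\tau)$ in norm. The grid depends only on $n$.
\item[Step 2.] Compute $R$ with $\norm{(\wt E+\wt F)R-I}\le\eta/2$ as in Lemma \ref{lem:newton}.
\item[Step 3.] Set $C=(1-2\eta)(\wt E-\wt F)R$ and $P=(I+C)/2$. Compute $(\xi,\bar u,\bar v)=\mbox{\sc Mpr}(P,\tilde u,\tilde v)$.
\item[Step 4.] Choose powers of two $t_i$ with $\bar u_i/(t_i^2\bar v_i)\in[\frac12,2]$. Return $D$ as in \eqref{eq:DT} and
$T=\left[\begin{smallmatrix}R&2R\xi\\0&2\end{smallmatrix}\right]$.
\end{description}
\end{algorithm}

\begin{proposition}\label{prop:stage}
There is an integer $\beta=O(\log n)$ with $2^\beta\ge n+1$ for which the following holds. Let $Z$ be a frame and let $\wt Z$ have $O(\log n)$-bit entries, with $\norm{\wt Z-Z}\le2^{-\beta}$. Then {\sc Stage}$(\wt Z)$ returns in $O(n^\omega\log^4n)$ bit operations a $1$-step $(D,T)$ such that $DZT$ is a frame.
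\end{proposition}
\begin{proof}
We require $2^{-\beta}\le\eta/(32\tau)$. After Step 1, $\norm{\wt Z-Z}\le\eta/(16\tau)$, so $\wt E\pm\wt F$ is within $\eta/(8\tau)$ of $E\pm F$. The singular values of $\wt E+\wt F$ therefore lie in $[(1-\eta/8)/\tau,\,2\tau]$. Hence Lemma \ref{lem:newton} applies, and $\norm{R}\le2\tau$.

Put $E'=ER$ and $F'=FR$. These matrices satisfy (F1), and
\[
\norm{E'+F'-I}\le\eta,\qquad \norm{(\wt E-\wt F)R-(E'-F')}\le\eta/4 .
\]
By \eqref{eq:F1}, $\norm{E'-F'}\le1+\eta$. It follows that $\norm{C}\le(1-2\eta)(1+5\eta/4)\le1$ and $\norm{C-(E'-F')}\le3\eta$. Consequently,
\begin{equation}\label{eq:PE}
\norm{P-E'}\le2\eta,\qquad\norm{I-P-F'}\le2\eta .
\end{equation}
In view of (F3), the data $(P,\tilde u,\tilde v)$ satisfy Assumption \ref{ass:mpr}. Thus \eqref{eq:out} holds, and $\norm{\xi}=\norm{\bar u+\bar v-\tilde u-\tilde v}\le23000n$.

Consider the point $u'=u+E'\xi$, $v'=v+F'\xi$, which lies exactly in the affine set described by $Z$. By \eqref{eq:PE}, both $\norm{u'-\bar u}$ and $\norm{v'-\bar v}$ are at most $\eta+46000n\eta\le0.005$. Since $\bar u,\bar v\ge\frac34e$, the ratios $u_i'/\bar u_i$ and $v_i'/\bar v_i$ lie in $[0.99,1.01]$. Therefore
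\begin{equation}\label{eq:true}
u',v'>0,\qquad u_i'v_i'\ge64^2,\qquad\inprod{u'}{v'}\le40000n,\qquad
\varrho_i:=\frac{u_i'}{t_i^2v_i'}\in[\tfrac14,4].
\end{equation}

Let $\Theta=\Diag(t_1,\ldots,t_n)$. Then
\[
DZT=\begin{bmatrix}\Theta^{-1}E'&2\Theta^{-1}u'\\ \Theta F'&2\Theta v'\end{bmatrix}
=:\begin{bmatrix}E^+&u^+\\F^+&v^+\end{bmatrix}.
\]
Condition (F1) holds because $\inprod{E^+y}{F^+y}=\inprod{E'y}{F'y}$ for all $y$. We have $(u_i^+)^2=4u_i'v_i'\varrho_i$ and $(v_i^+)^2=4u_i'v_i'/\varrho_i$. By \eqref{eq:true}, both are at least $64^2$ and their sum is at most $17u_i'v_i'$. This gives (F3), as $17\cdot40000\le7\cdot10^5$.

To check (F2), note that \eqref{eq:out} gives $t_i^{\pm2}\le2\cdot21000n/(3/4)\le\tau^2/4$. Using \eqref{eq:F1} for both $(E',F')$ and $(E^+,F^+)$, we get for every unit vector $y$
\begin{align*}
\norm{(E^+ +F^+)y}&\le\tfrac\tau2\big(\norm{E'y}+\norm{F'y}\big)\le\tfrac\tau2\sqrt2\,(1+\eta)\le\tau,\\
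\norm{(E^+ +F^+)y}^2&\ge\tfrac4{\tau^2}\big(\norm{E'y}^2+\norm{F'y}^2\big)\ge\tfrac2{\tau^2}(1-\eta)^2\ge\tfrac1{\tau^2}.
\end{align*}
Thus $DZT$ is a frame.

The entries of $D$ and $T$ are $O(\log n)$-bit numbers, with a constant that does not depend on $\beta$, because of Step 1. So we can take $\beta=O(\log n)$ large enough for $(D,T)$ to be a $1$-step and for $2^\beta\ge n+1$. The cost follows from Theorem \ref{thm:mpr} and Lemma \ref{lem:newton}.
\end{proof}

\subsection{The recursion and its bit complexity}

If we applied {\sc Stage} $h$ times and updated the frame after each call, every update would need $\Theta(h\log n)$ bits, and the cost would again be quadratic in $h$. We instead postpone the accurate updates. Below, $[Y]_b$ is the matrix $Y$ with its entries rounded to the nearest multiples of $2^{-b}$.

\begin{algorithm}[H]
\caption{{\sc Recip}: Recursively preconditioned interior-point method ({\sc Recip}$(\wt Z,h)$)}
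Here $h\ge1$ is a power of two. If $h=1$, return {\sc Stage}$(\wt Z)$. Otherwise do the following.
\begin{description}
\item[Step 1.] Compute $(D_1,T_1)=\mbox{\sc Recip}\big([\wt Z]_{2\beta h},\,h/2\big)$.
\item[Step 2.] Compute $(D_2,T_2)=\mbox{\sc Recip}\big([D_1\wt ZT_1]_{2\beta h},\,h/2\big)$.
\item[Step 3.] Return $(D_2D_1,\,T_1T_2)$.
\end{description}
\end{algorithm}

\begin{theorem}[Bit complexity of {\sc Recip}]\label{thm:recip}
Let $Z$ be a frame. Suppose that the entries of $\wt Z$ are multiples of $2^{-4\beta h}$ and that $\norm{\wt Z-Z}\le2^{-3\beta h}$. Then {\sc Recip}$(\wt Z,h)$ returns an $h$-step $(D,T)$ such that $DZT$ is a frame. It calls {\sc Stage} $h$ times and uses $O(n^\omega h\log^4(nh))$ bit operations.
\end{theorem}
\begin{proof}
For $h=1$ this is Proposition \ref{prop:stage}. Let $h\ge2$ and assume the statement for $h/2$. The rounding $[\cdot]_{2\beta h}$ produces multiples of $2^{-4\beta(h/2)}$, and it changes a $2n\times(n+1)$ matrix by at most $n2^{-2\beta h}$ in norm. As $n+1\le2^{\beta}\le2^{\beta h/2}$, we have
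\[
\norm{[\wt Z]_{2\beta h}-Z}\le(n+1)2^{-2\beta h}\le2^{-3\beta h/2}.
\]
By induction, $(D_1,T_1)$ is an $(h/2)$-step and $Z_1:=D_1ZT_1$ is a frame. Since $\norm{D_1}\norm{T_1}\le2^{\beta h}$,
\[
\norm{[D_1\wt ZT_1]_{2\beta h}-Z_1}\le2^{\beta h}2^{-3\beta h}+n2^{-2\beta h}\le2^{-3\beta h/2}.
\]
By induction again, $(D_2,T_2)$ is an $(h/2)$-step and $D_2Z_1T_2=(D_2D_1)Z(T_1T_2)$ is a frame. The pair $(D_2D_1,T_1T_2)$ is an $h$-step by definition.

Frames have norm $O(\sqrt n)$, so all entries that occur are $O(\beta h)$-bit numbers. Apart from the two recursive calls, the work consists of $O(1)$ matrix products with such entries. The cost $\mathcal C(h)$ thus satisfies
\[
\mathcal C(h)\le2\,\mathcal C(h/2)+O\big(n^\omega\beta h\log(\beta h)\big),\qquad \mathcal C(1)=O(n^\omega\log^4n),
\]
and the stated bound follows.
\end{proof}

\begin{remark}
The conclusion concerns the exact matrix $Z$, although the algorithm sees only $\wt Z$ and never forms the intermediate frames. Truncation affects which steps are chosen. It cannot cause infeasibility, since any matrix $T$ of the form \eqref{eq:DT} moves the iterate inside the exact affine set.
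\end{remark}

\section{Solving the linear systems arising in {\sc Recip}}
\label{sec:ls}

The only linear systems in {\sc Recip} are those in Step 2 of {\sc Stage}. Their matrix $S=\wt E+\wt F$ has its singular values in $[1/(2\tau),2\tau]$, so
\begin{equation}\label{eq:cond}
{\rm cond}(S)\le4\tau^2=10^6n .
\end{equation}
The classical Newton--Schulz iteration (see, e.g., \cite{PR}) is therefore sufficient. We include the short error analysis.

\begin{lemma}\label{lem:newton}
Let $S\in\R^{n\times n}$ have $O(\log n)$-bit entries and singular values in $[1/(2\tau),2\tau]$. A matrix $R$ with $O(\log n)$-bit entries and $\norm{SR-I}\le\eta/2$ can be computed with $O(\log n)$ products of matrices with $O(\log n)$-bit entries.
\end{lemma}
\begin{proof}
Let $\alpha$ be the power of two in $(1/(8\tau^2),1/(4\tau^2)]$. Put $\delta_0=1/(32\tau^4)$ and $\epsilon=\min(\delta_0,\eta)/8$. Start from $X_0=\alpha S^T$, for which $\norm{I-SX_0}\le1-\delta_0$. Let $X_{j+1}$ be $X_j(2I-SX_j)$, rounded to a fixed grid of width $2^{-O(\log n)}$ so that the change is at most $\epsilon/(2\tau)$ in norm. Since $I-SX(2I-SX)=(I-SX)^2$, we have $\norm{I-SX_j}\le r_j$, where $r_0=1-\delta_0$ and $r_{j+1}=r_j^2+\epsilon$.

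While $r_j\ge1/2$, it holds that $1-r_{j+1}\ge\frac32(1-r_j)-\epsilon\ge\frac54(1-r_j)$. Once $r_j\le1/2$, it holds that $r_{j+1}\le r_j/2+\epsilon\le1/2$. Hence $r_j\le3\epsilon\le\eta/2$ after $O(\log n)$ steps. Throughout, $\norm{X_j}\le2\norm{S^{-1}}\le4\tau$.
\end{proof}

\begin{remark}
The Newton systems of \cite{LST} have effective condition number at most $1+\norm{A}^2\sigma_k^2/\tau_k$, where $\sigma_k$ and $\tau_k$ are the penalty and proximal parameters of that paper, and fast convergence requires a large $\sigma_k$. The bound \eqref{eq:cond} involves neither the data nor the accuracy, and it coexists with a fixed linear rate of convergence. The price is a dense preconditioner, namely the product of the matrices $R$. Theorem \ref{thm:recip} shows that maintaining it costs only logarithmic factors.
\end{remark}

\section{Starting point and finite termination of {\sc Recip}}
\label{sec:exact}

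We return to LCP$(M,q)$, and from now on $M$ has order $n$.

\subsection{An initial frame}

We add one artificial variable in the manner of \cite{KMY}.

\begin{theorem}[Approximate solutions]\label{thm:approx}
Suppose that Assumption \ref{ass:mono} holds, that the entries of $M$ and $q$ are $\ell$-bit numbers, and that $2^\ell\ge2(n+1)$. In $O(n^\omega\ell\log^4(n\ell))$ bit operations, one can deterministically compute $x,s>0$ with $O(\ell\log(n+1))$-bit entries and $\inprod{x}{s}\le2^{-\ell}$ that have the following property. If LCP$(M,q)$ has a solution $x^*$ with $\norm{x^*}_\infty\le2^\ell$, then
\[
\norm{s-Mx-q}_\infty\le2^{-\ell},\qquad\inprod{x-x^*}{M(x-x^*)}\le2^{-\ell}.
\]
\end{theorem}
\begin{proof}
Let $\rho=2^\ell$, $\sigma=2^{3\ell}$ and $r=\sigma e-\rho Me-q$. Since $\norm{\rho Me+q}_\infty\le(n+1)2^{2\ell}\le\sigma/2$, the entries of $r$ lie in $[\sigma/2,3\sigma/2]$. Define
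\[
\widehat M=\begin{bmatrix}M&r/\rho\\-r^T/\rho&0\end{bmatrix},\qquad
\hat q=\begin{bmatrix}q\\ \sigma+r^Te\end{bmatrix},\qquad
Z=\begin{bmatrix}I&64e\\(\rho/\sigma)\widehat M&64e\end{bmatrix}.
\]
The matrix $\widehat M$ is monotone and $\widehat M(\rho e)+\hat q=\sigma e$. Moreover, $\norm{(\rho/\sigma)\widehat M}\le\frac12+\frac32\sqrt n$. Hence the singular values of $I+(\rho/\sigma)\widehat M$ lie in $[1,3\sqrt n]$, and $Z$ is a frame of order $n+1$. Its entries are multiples of $2^{-4\ell}$.

Let $h$ be the smallest power of two with $h\ge3\ell+3$, and compute $(D,T)=\mbox{\sc Recip}(Z,h)$. By Theorem \ref{thm:recip}, the cost is as stated and $DZT$ is a frame. Write the last column of $T$ as $(\xi,2^h)$, and set
\[
\hat x=\rho(e+2^{-h-6}\xi),\qquad\hat s=\widehat M\hat x+\hat q=\sigma e+2^{-h-6}\rho\widehat M\xi .
\]
The last column of $ZT$ is $2^{h+6}(\hat x/\rho,\,\hat s/\sigma)$. By (F3) for $DZT$ and the form of $D$, we have $\hat x,\hat s>0$ and
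\[
\inprod{\hat x}{\hat s}\le\rho\sigma\,4^{-h-6}\cdot3.5\cdot10^5(n+1)\le86(n+1)2^{4\ell-2h}\le2^{-\ell}.
\]
We return the first $n$ entries $x,s$ of $\hat x,\hat s$.

Suppose that $x^*$ is as in the statement, and let $\hat x^*=(x^*,0)$ and $\hat s^*=\widehat M\hat x^*+\hat q$. Then $\hat s^*_{n+1}=\sigma+r^T(e-x^*/\rho)\ge\sigma$, so $\hat x^*$ solves LCP$(\widehat M,\hat q)$. It follows that
\[
0\le\inprod{x-x^*}{M(x-x^*)}=\inprod{\hat x-\hat x^*}{\hat s-\hat s^*}\le\inprod{\hat x}{\hat s}-\sigma\hat x_{n+1}.
\]
This proves the second inequality and shows that $\hat x_{n+1}\le2^{-\ell}/\sigma$. The first inequality follows from $s-Mx-q=\hat x_{n+1}r/\rho$.
\end{proof}

\subsection{Finite termination}

To obtain an exact solution without solving a further linear system, we use a small Tikhonov regularization, as Mangasarian and Meyer \cite{MM} did for LP, followed by continued fractions.

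\begin{assumption}\label{ass:L}
The data $M,q$ are integral, and $L\ge\max(n,2)$ is an integer such that all minors of $[M,\,q]$ have absolute value at most $2^L$.
\end{assumption}

Let $H=4^L$ and $\delta=H^{-6}$. Since $M+\delta I$ is positive definite, LCP$(M+\delta I,q)$ has a unique solution $x^\delta$ \cite[Theorem 3.1.6]{CPS}.

\begin{lemma}\label{lem:tik}
Suppose that Assumptions \ref{ass:mono} and \ref{ass:L} hold and that LCP$(M,q)$ is solvable. Then $\norm{x^\delta}\le H$. Moreover, LCP$(M,q)$ has a rational solution $x^\circ$ whose entries have a common denominator at most $H$, and $\norm{x^\delta-x^\circ}_\infty\le2H^{-4}$.
\end{lemma}
\begin{proof}
The solution set contains a nonempty face of the pointed polyhedron $\{x\ge0\mid Mx+q\ge0\}$, and hence a vertex $x^*$. By Cramer's rule, $\norm{x^*}\le\sqrt n\,2^L\le H$. Let $s^*=Mx^*+q$ and $s^\delta=(M+\delta I)x^\delta+q$. Complementarity and monotonicity give
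\[
0\ge\inprod{x^\delta-x^*}{s^\delta-s^*}\ge\delta\inprod{x^\delta-x^*}{x^\delta},
\]
so $\norm{x^\delta}\le\norm{x^*}\le H$.

Let $B$ be the support of $x^\delta$, so that $(M_{BB}+\delta I)x_B^\delta=-q_B$. By Cramer's rule, $x_i^\delta=\pi_i(\delta)/\chi(\delta)$, where $\chi(\lambda)=\det(M_{BB}+\lambda I)$ and the $\pi_i$ are integer polynomials, with $\pi_i=0$ for $i\notin B$. (If $B$ is empty, $\chi=1$.) Each of these polynomials is a signed sum of at most $2^n$ terms, and each term is a power of $\lambda$ times a minor of $[M,\,q]$ or times $1$. Thus the absolute values of its coefficients sum to at most $H$.

Let $\chi_k\lambda^k$ be the lowest nonzero term of $\chi$. If $\pi_i$ had a nonzero term of degree less than $k$, then $|\pi_i(\delta)|\ge\delta^{k-1}/2$ and $|\chi(\delta)|\le H\delta^k$. This would give $x_i^\delta\ge1/(2H\delta)>H$, which is impossible. Hence
\[
\chi(\delta)=\delta^k(\chi_k+\epsilon_0),\qquad\pi_i(\delta)=\delta^k(\pi_{ik}+\epsilon_i),\qquad|\epsilon_0|,|\epsilon_i|\le H\delta,
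\]
where $\pi_{ik}$ and $\chi_k$ are integers and $1\le|\chi_k|\le H$. Set $x_i^\circ=\pi_{ik}/\chi_k$ and $s^\circ=Mx^\circ+q$. Then
\[
|x_i^\delta-x_i^\circ|=\frac{|\epsilon_i-\epsilon_0x_i^\delta|}{|\chi_k|}\le2H^2\delta=2H^{-4},\qquad
|s_i^\delta-s_i^\circ|\le n2^L\cdot2H^2\delta+H\delta\le3H^{-3}.
\]
Both errors are less than $1/H$, whereas every nonzero entry of $x^\circ$ or $s^\circ$ has absolute value at least $1/H$. So $x^\circ$ and $s^\circ$ are nonnegative, and they vanish wherever $x^\delta$ and $s^\delta$ do, respectively. Thus $x^\circ$ solves LCP$(M,q)$.
\end{proof}

\begin{theorem}[Exact solutions]\label{thm:exact}
Under Assumptions \ref{ass:mono} and \ref{ass:L}, a deterministic algorithm, given $M$, $q$ and $L$, finds an exact solution of LCP$(M,q)$, or correctly reports that there is none, in $O(n^\omega L\log^4L)$ bit operations.
\end{theorem}
\begin{proof}
Apply Theorem \ref{thm:approx} to $(M+\delta I,q)$ with $\ell=28L$, and let $x$ be the output. For each $i$, compute the last convergent of the continued fraction of $x_i$ whose denominator is at most $H$. For a $b$-bit number this takes $O(b\log^2b)$ bit operations by the fast Euclidean algorithm \cite{Schonhage,HH}, and here $b=O(L\log(n+1))$. Form the least common denominator of these $n$ fractions, stopping if it exceeds $H$. If it does not, test exactly whether the fractions solve LCP$(M,q)$. Return them if they do, and in every other case report that there is no solution. All this is within the stated cost, and a returned vector is always a solution.

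It remains to show that the test succeeds when a solution exists. In that case $\norm{x^\delta}_\infty\le H\le2^\ell$, so Theorem \ref{thm:approx} gives $\delta\norm{x-x^\delta}^2\le2^{-28L}$, that is, $\norm{x-x^\delta}\le H^{-4}$. By Lemma \ref{lem:tik},
\[
|x_i-x_i^\circ|\le3H^{-4}<\frac1{2H^2}.
\]
By Legendre's theorem, $x_i^\circ$ is a convergent of $x_i$. Later convergents are closer to $x_i$, and distinct fractions with denominators at most $H$ differ by at least $H^{-2}$. So $x_i^\circ$ is the last convergent with denominator at most $H$, and the algorithm returns $x^\circ$.
\end{proof}

We can now state the result for linear and quadratic programming.

\begin{theorem}\label{thm:lp}
(a) Let $\Delta\ge1$ be a given bound on the absolute values of the minors of $\left[\begin{smallmatrix}A&b\\c^T&0\end{smallmatrix}\right]$, and let $L=n+1+\lceil\log\Delta\rceil$. In $O(n^\omega L\log^4L)$ bit operations, a deterministic algorithm finds exact optimal solutions of (P) and (D), or determines that (P) is infeasible, or determines that (P) is unbounded.

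(b) Let $G$ be a symmetric positive semidefinite integer matrix, and let the entries of $G,A,b,c$ be at most $2^\ell$ in absolute value, $\ell\ge1$. Then the problem $\min\{\frac12x^TGx+c^Tx\mid Ax=b,\ x\ge0\}$, which is (P) when $G=0$, can be solved in the same sense in $\wt O(n^{\omega+1}\ell)$ bit operations.
\end{theorem}
\begin{proof}
Let $\widehat A=[A;-A]$ and $\hat b=[b;-b]$. With $y$ written as a difference of nonnegative vectors, the KKT conditions form the LCP of order $n+2m\le3n$ with
\[
M=\begin{bmatrix}G&-\widehat A^T\\ \widehat A&0\end{bmatrix},\qquad q=\begin{bmatrix}c\\-\hat b\end{bmatrix}.
\]
The matrix $M$ is monotone. The LCP is solvable exactly when the problem is feasible and bounded below \cite[Section 2.8]{CPS}. If it is not solvable, a second run with $G=0$ and $c=0$ decides feasibility.

For (a) we have $G=0$. A square submatrix of $M$ is then block anti-diagonal, so its determinant is zero or, up to sign, a product of at most two minors of $A$. For a submatrix that uses the column $q$, write $q=(c,0)+(0,-\hat b)$ and argue in the same way for each term. Thus all minors of $[M,\,q]$ are at most $2\Delta^2$ in absolute value, and Assumption \ref{ass:L} holds with $3L$ in place of $L$. For (b), Hadamard's inequality shows that it holds with a parameter $O(n(\ell+\log n))$. In both cases the claim follows from Theorem \ref{thm:exact}.
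\end{proof}

\begin{remark}
For a solvable problem, $\Delta$ need not be known. One can start from $L=n$ plus the bit length of the largest entry, and double $L$ until the exact test in the proof of Theorem \ref{thm:exact} succeeds. This changes the cost only by a constant factor.
\end{remark}

\section{Conclusion}

We have presented {\sc Recip}, a deterministic interior-point method that solves linear programs, convex quadratic programs and monotone complementarity problems exactly in $O(n^\omega L\log^4L)$ bit operations. This saves a factor of $L\ge n$, up to logarithms, over the best earlier bound known to us. All its linear systems have condition number $O(n)$ and are solved with $O(\log n)$-bit numbers, so the ill-conditioning of interior-point methods costs no more than logarithmic factors in the worst case.

The result is a complexity bound: the constants are large, and we report no numerical experiments. The frames are dense, so {\sc Recip} gains nothing from sparsity, from a matrix-free representation of $A$, or from $m\ll n$. It would be of interest to retain the linear dependence on $L$ in these settings and for semidefinite programming. Finally, a square linear system with $\ell$-bit integer entries can be solved exactly in $\wt O(n^\omega\ell)$ bit operations by high-order lifting \cite{Storjohann}, which is faster than elimination by a factor of $n$. We do not know whether this last factor can also be saved for LP.

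\end{document}
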